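\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{FRL}{The Favre--Rivera-Letelier Inequality}
\newtheorem*{ZD}{Zdunik's Theorem}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cn}{\mathcal{C}_n}
\newcommand{\s}{\sigma}
\newcommand{\diam}{\operatorname{diam}}

\title[The Size of Hyperbolic Components]{On the Size of the Hyperbolic Components\\ of the Mandelbrot Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the size and the shape of a typical hyperbolic component of the Mandelbrot set. As the period $n$ tends to infinity, almost all components are exponentially close, after rescaling, to a cardioid, and have diameter $4^{-n+o(n)}$. Among the components near a given parameter $c$, the logarithm of the diameter is approximately Gaussian with mean $-n\log 4$ and variance $4\s(c)^2n$, where $\s$ is an explicit continuous function. We obtain a similar law for the derivative of the polynomial defining the centres, evaluated at its roots, and an asymptotic formula for the logarithm of its discriminant.
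\end{abstract}

\maketitle

\section{Introduction}

The basic theory of the Mandelbrot set was laid down by Douady and Hubbard~\cite{DH} in the early 1980s. Let $f_c(z)=z^2+c$ and let $P_k(c)=f_c^{k}(0)$ be the $k$th iterate of the critical point. For $k\geq 1$ this is a monic polynomial in $c$ of degree $2^{k-1}$ with integer coefficients. The Mandelbrot set is
\[
M=\big\{c\in\C: |P_k(c)|\leq 2 \text{ for all } k\big\}.
\]
Douady and Hubbard constructed a conformal map $\Psi$ from $\{|w|>1\}$ onto $\C\setminus M$ with $\Psi(w)\sim w$ at infinity. Its radial limits carry the uniform measure on the unit circle to the harmonic measure $\mu$ of $M$, whose support is $\partial M$.

They also described the \emph{hyperbolic components}, that is, the connected components $W$ of the set of $c$ for which $f_c$ has an attracting cycle in $\C$. This cycle is unique, its period is constant on $W$, and its multiplier $\lambda_W$ maps $W$ conformally onto the unit disc. The point $\lambda_W^{-1}(0)$ is the \emph{centre} of $W$. We write $\Cn$ for the set of centres of period $n$, and $W_c$ for the component with centre $c$. Thus $\Cn$ consists of the roots of $P_n$ which are not roots of any of $P_1,\dots,P_{n-1}$. As Gleason observed, $P_n'\equiv 1 \pmod 2$, so the roots of $P_n$ are simple and
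\[
N(n):=\#\,\Cn=2^{n-1}+O(2^{n/2}).
\]

The position of a typical component is well understood. Levin~\cite{Levin} proved that $\Cn$ becomes equidistributed with respect to $\mu$, and rates of convergence were found by Favre and Rivera-Letelier~\cite{FRL} and by Gauthier and Vigny~\cite{GV}.

Much less is known about its size, which varies enormously within one period. Computations show components attached to the main cardioid with diameter about $n^{-2}$, while the component nearest to $-2$ has diameter about $16^{-n}$. There is a standard heuristic, found for real parameters in the work of Yorke, Grebogi, Ott and Tedeschini-Lalli~\cite{YGOT} (see also Milnor~\cite{Milnor}). If one treats $f_c$ as linear at each point of the cycle other than the critical point, then $W_c$ should be a copy of the main cardioid scaled by
\be\label{size}
s(c)=\frac{1}{(f_c^{n-1})'(c)\,P_n'(c)}\qquad (c\in\Cn).
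\ee
Eckmann and Epstein~\cite{EE} justified this picture for certain sequences of components converging to a parameter with preperiodic critical point; see also McMullen~\cite{McMullen}. Such a sequence accounts for a vanishing proportion of the components. Two questions therefore arise. Is the heuristic correct for a typical component, and how large is $s(c)$?

The closest results that we know of concern $\mu$-almost every parameter. Graczyk and \'Swi\k{a}tek~\cite{GS1} and Smirnov~\cite{Smirnov} showed that $|(f_c^k)'(c)|$ grows exponentially for such $c$, and the exponent was later identified as $\log 2$ in~\cite{GS2}. For a fixed map, Przytycki, Urba\'nski and Zdunik~\cite{PUZ} studied the Gaussian fluctuations of $\log|(f^k)'|$ along typical orbits, in connection with Makarov's law of the iterated logarithm~\cite{Makarov}. None of these theorems applies to the centres, which do not even lie in the support of $\mu$.

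In this paper we answer both questions. To state the results, define polynomials $a_m(c)$ by the identity of formal power series
\be\label{def a}
e^{2H(x)}=e^{H(x^2)}-cx,\qquad H(x)=\sum_{m\geq 1}a_m(c)x^m.
\ee
For example, $a_1=-c/2$ and $a_2=-(c^2+c)/4$. For $c\in M$, define $\s(c)\geq 0$ by
\be\label{def sigma}
\s(c)^2=\frac12\sum_{m \text{ odd}}\Big|\sum_{j\geq 0}a_{2^jm}(c)\Big|^2.
\ee
Lemma~\ref{variance} shows that $\s$ is continuous on $M$ and vanishes only at $0$ and $-2$.

\begin{thm}\label{main}
Let $a<b$, and let $B\subset\C$ be a Borel set with $\mu(\partial B)=0$. Then, as $n\to\infty$,
\begin{multline*}
\frac{1}{N(n)}\#\bigg\{c\in\Cn\cap B:\frac{\log\diam W_c+n\log 4}{2\s(c)\sqrt n}\in[a,b]\bigg\}\\
=\frac{\mu(B)}{\sqrt{2\pi}}\int_a^b e^{-x^2/2}\,dx+o(1).
\end{multline*}
\end{thm}

In particular, almost all components of period $n$ have diameter $4^{-n+o(n)}$, and asymptotically half of them have diameter greater than $4^{-n}$. The factor $\s(c)$ cannot be replaced by a constant.

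\begin{cor}\label{mixture}
Let $c$ be chosen uniformly from $\Cn$. Then $n^{-1/2}\log(4^n\diam W_c)$ has a limiting distribution, with characteristic function
\[
\xi\longmapsto\int e^{-2\s(c)^2\xi^2}\,d\mu(c).
\]
This distribution is not Gaussian.
\end{cor}

Our second theorem confirms the heuristic.

\begin{thm}\label{shape}
For all but $O\big(N(n)n^{-1/11}\big)$ of the centres $c\in\Cn$ we have, uniformly for $|\zeta|<1$,
\be\label{cardioid}
\lambda_{W_c}^{-1}(\zeta)=c+s(c)\Big(\frac{\zeta}{2}-\frac{\zeta^2}{4}+O(2^{-n/2})\Big),
\ee
and the area of $W_c$ is $\big(\tfrac{3\pi}{8}+O(2^{-n/2})\big)|s(c)|^2$.
\end{thm}

We also find the distribution of the derivative of $P_n$ at its roots. For the Riemann zeta-function, the corresponding statement is a conditional theorem of Hejhal~\cite{Hejhal}.

\begin{thm}\label{derivative}
With $a$, $b$ and $B$ as in Theorem~\ref{main},
\begin{multline*}
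\frac{1}{N(n)}\#\bigg\{c\in\Cn\cap B:\frac{\log|P_n'(c)|-n\log 2}{\s(c)\sqrt n}\in[a,b]\bigg\}\\
=\frac{\mu(B)}{\sqrt{2\pi}}\int_a^b e^{-x^2/2}\,dx+o(1).
\end{multline*}
Moreover, the discriminant of $P_n$ satisfies
\[
\log|\operatorname{disc}P_n|=2^{n-1}\big(n\log 2+O(n^{10/11})\big).
\]
\end{thm}

Let us explain where the difficulty lies. Apart from a small error, $\log|s(c)|$ is determined by the sum of $\log|P_k(c)|$ over $1\leq k<n$. Equidistribution of the centres handles any fixed number of these terms, but we need nearly all of them at once, and the degree of $P_k$ is then almost as large as the number of centres. We get round this by measuring test functions in the Dirichlet norm. A truncation of $\log|P_k|$ has Dirichlet integral roughly $2^k$, while the centres, being a Galois-stable set of algebraic integers, approximate $\mu$ with energy roughly $2^{-n}$. This controls all but the last $O(\log n)$ terms, and those are bounded by using the periodicity of the orbit.

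Section~\ref{sec:approx} gives approximate formulas for $s(c)$, $P_n'(c)$ and $W_c$ at centres satisfying three inequalities. Section~\ref{sec:lemmas} contains the comparison between $\Cn$ and $\mu$, together with a coefficient estimate. The moment bounds of Section~\ref{sec:moments} show that the three inequalities usually hold. Theorem~\ref{main} and its corollary are proved in Section~\ref{sec:main}, and the other two theorems in Section~\ref{sec:other}.

From now on $n$ is sufficiently large. Implied constants are absolute unless a subscript shows otherwise. We write $\|\cdot\|$ for the $L^2$ norm with respect to the uniform probability measure on the unit circle, and $dA$ for area measure.

\section{Approximate Formulas}\label{sec:approx}

Put $X_0=0$, $D_0=1$, and for $k\geq 1$
\[
X_k(c)=\sum_{j=1}^k\log|P_j(c)|,\qquad D_k(c)=(f_c^k)'(c)=\prod_{j=1}^k 2P_j(c),
\]
so that $|D_k|=2^ke^{X_k}$. From $P_{k+1}'=2P_kP_k'+1$ we see that $|P_k'|\leq 4^k$ on $M$, and that
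\be\label{T}
T_k:=\frac{P_k'}{D_{k-1}}=\sum_{j=0}^{k-1}\frac1{D_j}
\ee
wherever $D_{k-1}\neq0$. In this notation \eqref{size} reads $s=1/(D_{n-1}^2T_n)$.

We fix the parameters
\be\label{KL}
K=n-\lceil 7\log_2 n\rceil,\qquad L=\lfloor n^{3/5}\rfloor,
\ee
where $\log_2$ is the logarithm to base $2$. We call a centre $c\in\Cn$ \emph{regular} if
\be\label{regular}
\begin{gathered}
\max_{k\leq K}|X_k(c)|\leq n^{5/9},\qquad \max_{k\leq L}|X_k(c)|\leq n^{2/5},\\
\big|\log|2^{1-L}P_L'(c)|\big|\leq n^{2/5}.
\end{gathered}
\ee
These conditions involve only polynomials of degree less than $2^K$.

\begin{lem}\label{approx}
If $c\in\Cn$ is regular, then
\be\label{all k}
\max_{k<n}|X_k(c)|\leq 2n^{5/9},\qquad \log|T_n(c)|\ll n^{2/5},
\ee
and
\begin{align}
\log|P_n'(c)|&=n\log 2+X_K(c)+O(n^{2/5}\log n),\label{approx P}\\
\log|s(c)|&=-n\log 4-2X_K(c)+O(n^{2/5}\log n).\label{approx s}
\end{align}
\end{lem}

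\begin{lem}\label{approx W}
If $c\in\Cn$ is regular, then both conclusions of Theorem~\ref{shape} hold for $c$. In particular, $\diam W_c\asymp|s(c)|$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{approx}]
The critical orbit stays in the disc $|z|\leq 2$, on which $f_c$ has Lipschitz constant $4$. Let $K<k<n$ and $j=n-k$. Since $f_c^j(P_k)=P_n=0$,
\[
|P_j|=|f_c^j(0)-f_c^j(P_k)|\leq 4^j|P_k|.
\]
Here $j\ll\log n$, so $j\leq L$ and $\log|P_j|\geq-2n^{2/5}$ by \eqref{regular}. As $|P_k|\leq2$, it follows that $\log|P_k|\ll n^{2/5}$. Hence
\be\label{tail}
X_k=X_K+O(n^{2/5}\log n)\qquad(K\leq k<n),
\ee
which gives the first part of \eqref{all k}.

Next, $\log|T_L|=\log|2^{1-L}P_L'|-X_{L-1}$ is at most $2n^{2/5}$ in absolute value. By \eqref{T},
\[
|T_n-T_L|\leq 2^{1-L}\exp(2n^{5/9})\leq\tfrac12|T_L|,
\]
because $3/5>5/9$. This proves the second part of \eqref{all k}. Finally, \eqref{approx P} and \eqref{approx s} follow from \eqref{tail} and the identities $P_n'=D_{n-1}T_n$ and $s=1/(D_{n-1}^2T_n)$.
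\end{proof}

\begin{proof}[Proof of Lemma~\ref{approx W}]
In this proof $P_k$, $D_k$, $T_k$ and $s$ are evaluated at $c$, and $D=D_{n-1}$. For $|z|,|t|\leq2$ and $1\leq k\leq n$, set
\[
\delta_k=f_{c+st}^k(z/D)-P_k,\qquad y_k=\frac{D^2\delta_k}{D_{k-1}}.
\]
Then $\delta_1=z^2/D^2+st$ and $\delta_{k+1}=2P_k\delta_k+\delta_k^2+st$. Since $D^2s=1/T_n$, this becomes
\[
y_1=z^2+\frac{t}{T_n},\qquad
y_{k+1}=y_k+\frac{t}{T_nD_k}+\frac{D_{k-1}^2}{D_kD^2}\,y_k^2\qquad(1\leq k<n).
\]
By \eqref{all k}, the coefficient of $y_k^2$ is at most $2^{-n+o(n)}$ in modulus, and $|T_k/T_n|\leq 2^{o(n)}$, uniformly in $k$ and $c$. We claim that
\[
\big|y_k-z^2-t\,T_k/T_n\big|\leq k\,2^{-2n/3}.
\]
This is true for $k=1$. If it holds for $k$, then $|y_k|\leq 2^{o(n)}$, so the quadratic term in the recursion is at most $2^{-2n/3}$, and it holds for $k+1$ by \eqref{T}. Taking $k=n$ and using $P_n=0$, we obtain
\be\label{normal form}
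D\,f_{c+st}^n(z/D)=z^2+t+E(z,t),\qquad E(z,t)\ll 2^{-n/2}.
\ee
By Cauchy's estimates, the first and second derivatives of $E$ obey the same bound for $|z|,|t|\leq1$.

Let $|\zeta|<11/10$. The map \eqref{normal form} fixes $z$ with multiplier $\zeta$ exactly when $(z,t)$ is a fixed point of
\[
(z,t)\longmapsto\big(z_*,\;z_*-z_*^2-E(z,t)\big),\qquad\text{where } z_*=\tfrac12\big(\zeta-\partial_zE(z,t)\big).
\]
This is a contraction of the bidisc $|z|,|t|\leq1$ into itself. Its fixed point $(z(\zeta),t(\zeta))$ is holomorphic in $\zeta$, and
\[
t(\zeta)=\frac\zeta2-\frac{\zeta^2}4+O(2^{-n/2}).
\]
By uniqueness $t(0)=0$. For $|\zeta|<1$ the parameters $c+st(\zeta)$ have attracting cycles and form a connected set containing $c$. They therefore lie in $W_c$, and $\lambda_{W_c}(c+st(\zeta))=\zeta$. This proves \eqref{cardioid}. On the unit disc $t'(\zeta)=\frac12(1-\zeta)+O(2^{-n/2})$, and integrating $|st'(\zeta)|^2$ gives the area.
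\end{proof}

\section{Some Preliminary Lemmas}\label{sec:lemmas}

We shall use Koebe's distortion theorem in the following form. Suppose that $F$ is univalent and has no zeros in $|u|>\rho$, and that $F(u)\sim u$ at infinity. Then $\rho/F(\rho/z)$ is a normalised univalent function on the unit disc, and so (see~\cite[Chapter 2]{Duren})
\be\label{koebe}
|F(u)|\geq|u|\Big(1-\frac{\rho}{|u|}\Big)^2\quad(|u|>\rho),\qquad
\log\frac{F(u)}u\ll1\quad(|u|\geq2\rho).
\ee

The potential
\[
g(x)=\int\log|x-c|\,d\mu(c)
\]
is the Green function of $M$. It vanishes on $M$ and satisfies $g(\Psi(w))=\log|w|$. Applying \eqref{koebe} to $\Psi-c$, where $c\in M$, we find that $|x-c|\geq4\sinh^2(g(x)/2)$. Therefore
\be\label{holder}
0\leq g(x)\leq\operatorname{dist}(x,M)^{1/2}.
\ee

All of our information about averages over $\Cn$ comes from the next inequality. It is a case of the quantitative equidistribution theorem of~\cite{FRL}. We give their argument because we need to keep the parameter $\varepsilon$ free.

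\begin{FRL}
Let $\varphi:\C\to\mathbb R$ be Lipschitz with compact support, and let $0<\varepsilon<1$. Then
\begin{multline}\label{frl}
\bigg|\frac1{N(n)}\sum_{c\in\Cn}\varphi(c)-\int\varphi\,d\mu\bigg|
\leq\max_{\substack{c\in\Cn\\|x-c|=\varepsilon}}|\varphi(x)-\varphi(c)|\\
+\Big(\frac{\log(1/\varepsilon)}{N(n)}+2\sqrt\varepsilon\Big)^{1/2}\Big(\int|\nabla\varphi|^2\,dA\Big)^{1/2}.
\end{multline}
\end{FRL}

\begin{proof}
Let $\nu$ be the average over $c\in\Cn$ of the uniform probability measures on the circles $|x-c|=\varepsilon$. Replacing the average over $\Cn$ by $\int\varphi\,d\nu$ costs at most the first term on the right. Write
\[
I(\tau)=-\iint\log|x-y|\,d\tau(x)\,d\tau(y).
\]
By the sub-mean value inequality,
\[
I(\nu)\leq\frac{\log(1/\varepsilon)}{N(n)}-\frac1{N(n)^2}\log\prod_{\substack{c,c'\in\Cn\\c\neq c'}}|c-c'|.
\]
The product is a positive integer, since $\Cn$ is a Galois-stable set of algebraic integers. As $I(\mu)=0$, it follows from \eqref{holder} that
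\[
I(\nu-\mu)=I(\nu)+2\int g\,d\nu\leq\frac{\log(1/\varepsilon)}{N(n)}+2\sqrt\varepsilon.
\]
The measure $\nu-\mu$ has total mass zero, so its potential $U$ satisfies $\int|\nabla U|^2\,dA=2\pi I(\nu-\mu)$. We conclude by applying the Cauchy--Schwarz inequality to
\[
\int\varphi\,d(\nu-\mu)=-\frac1{2\pi}\int\nabla\varphi\cdot\nabla U\,dA.\qedhere
\]
\end{proof}

We apply this to functions of the truncated logarithm
\[
\Lambda(z)=\max\big\{-n,\min\{\log|z|,n\}\big\}.
\]

\begin{lem}\label{transfer}
Let $J\leq n$, and let $R_1,\dots,R_J$ be polynomials of degree at most $2^K$ with $|R_j|\leq4^n$ on $M$. Let $F:\C\times\mathbb R^J\to[-1,1]$ have Lipschitz constant at most $1$ in each variable, and put
\[
\varphi(c)=F\big(c,\Lambda(R_1(c)),\dots,\Lambda(R_J(c))\big).
\]
Then
\[
\frac1{N(n)}\sum_{c\in\Cn}\varphi(c)=\int\varphi\,d\mu+O\Big(\frac1n\Big).
\]
\end{lem}

\begin{proof}
Multiply $\varphi$ by a fixed smooth cut-off function equal to $1$ on $|c|\leq3$, and apply \eqref{frl} with $\varepsilon=e^{-n^2}$.

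By the maximum principle, $|R_j|\leq4^n\exp(2^Kg)$ on $\C$. Thus \eqref{holder} gives $R_j\ll4^n$ within distance $4^{-n}$ of $M$, and Cauchy's estimate gives $R_j'\ll16^n$ within distance $\varepsilon$. The Lipschitz constant of $\Lambda$ is $e^n$, so the first term in \eqref{frl} is $\ll n(16e)^ne^{-n^2}$.

By a change of variables,
\[
\int|\nabla(\Lambda\circ R_j)|^2\,dA=\deg R_j\int_{e^{-n}<|z|<e^n}\frac{dA(z)}{|z|^2}=4\pi n\deg R_j.
\]
Hence $\big(\int|\nabla\varphi|^2\,dA\big)^{1/2}\ll n^{3/2}2^{K/2}$. The second term in \eqref{frl} is therefore $\ll n^{5/2}2^{(K-n)/2}$, which is at most $1/n$ by \eqref{KL}.
\end{proof}

The last lemma of this section is an instance of the classical area method for multivalent functions (compare~\cite{Hayman}).

\begin{lem}\label{area}
Let $p$ be a positive integer. Suppose that $F$ is holomorphic in $|w|>1$, takes no value more than $p$ times, and satisfies $F(w)\sim w^p$ at infinity and
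\be\label{lower}
|F(w)|\geq|w|^p\big(1-|w|^{-p/2}\big)^2.
\ee
Write $\log(F(w)/w^p)=\sum_{j\geq1}\alpha_jw^{-j}$. Then for $y\geq p$,
\[
\sum_{j\geq y}|\alpha_j|^2\ll(p/y)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $r=e^{1/y}$ and $\kappa=(1-r^{-p/2})^2$, so that $\kappa\gg(p/y)^2$. For $R>r$, Parseval's identity gives
\[
\int_{r<|w|<R}\Big|\frac{F'}F\Big|^2dA=2\pi p^2\log\frac Rr+\pi\sum_{j\geq1}j|\alpha_j|^2(r^{-2j}-R^{-2j}).
\]
As $R\to\infty$, the image of this annulus lies in $\kappa r^p\leq|z|\leq(1+o(1))R^p$, and is covered at most $p$ times. So the integral is at most
\[
2\pi p\Big(p\log\frac Rr+\log\frac1\kappa+o(1)\Big).
\]
It follows that $\sum_j j|\alpha_j|^2r^{-2j}\leq2p\log(1/\kappa)$, whence
\[
\sum_{y\leq j<2y}|\alpha_j|^2\ll\frac py\log\frac{2y}p\ll\Big(\frac py\Big)^{1/2}.
\]
Now replace $y$ by $2y,4y,\dots$ and add.
\end{proof}

\section{Moment Calculations}\label{sec:moments}

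This section has two results. The first concerns harmonic measure, and the second carries it over to the centres.

\begin{prop}\label{maximal}
For every integer $J\geq1$,
\[
\int\max_{k\leq J}|X_k|^2\,d\mu\ll J\log^2(2J).
\]
\end{prop}

\begin{prop}\label{most regular}
All but $O\big(N(n)n^{-1/11}\big)$ of the centres in $\Cn$ are regular.
\end{prop}

\subsection{The Fourier Coefficients of $\log|P_k|$}
We recall some facts about the B\"ottcher coordinate from~\cite{DH} or~\cite[Chapter VIII]{CG}. Let $G_c$ be the Green function of the filled Julia set of $f_c$, and let $\rho_c=\exp G_c(0)$. There is an odd conformal map $\psi_c$ from $\{|u|>\rho_c\}$ onto $\{G_c>G_c(0)\}$ such that
\[
\psi_c(u)\sim u,\qquad f_c(\psi_c(u))=\psi_c(u^2).
\]
In particular $\psi_c$ has no zeros. Comparing the functional equation with \eqref{def a}, we get
\be\label{log psi}
\log\frac{\psi_c(u)}u=\sum_{m\geq1}a_m(c)u^{-2m},
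\ee
and \eqref{koebe} shows that $a_m(c)\ll(2\rho_c)^{2m}$. If $c\in M$, then $\rho_c=1$. If $c=\Psi(w)$ with $|w|>1$, then $\rho_c=|w|^{1/2}$ and $c=\psi_c(w)$.

Let $k\geq1$ and $p=2^{k-1}$. For $c=\Psi(w)$ we thus have $P_k(c)=\psi_c(w^p)$. By \eqref{koebe},
\[
|P_k(\Psi(w))|\geq|w|^p\big(1-|w|^{1/2-p}\big)^2\geq|w|^p\big(1-|w|^{-p/2}\big)^2.
\]
Since $P_k$ has degree $p$ and $\Psi$ is injective, Lemma~\ref{area} applies to $P_k\circ\Psi$. We set
\be\label{h}
h_k(w)=\log\frac{P_k(\Psi(w))}{w^{p}}=\sum_{m\geq1}a_m(\Psi(w))\,w^{-2^km}.
\ee
The terms of this series satisfy
\be\label{term}
a_m(\Psi(w))\,w^{-2^km}\ll\big(4|w|^{1-2^k}\big)^m.
\ee
Hence $h_k$ vanishes at infinity to order at least $2^k-1\geq p$. By Lemma~\ref{area} its coefficients are square summable. It therefore has boundary values in $L^2$, and
\[
\Re h_k(w)=\log|P_k(\Psi(w))|\qquad\text{for almost all } |w|=1.
\]

Let $\Delta_\ell$ be the orthogonal projection onto the span of the $w^{-j}$ with $2^\ell\leq j<2^{\ell+1}$. We have shown that
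\be\label{blocks}
h_k=\sum_{i\geq-1}\Delta_{k+i}h_k,\qquad\|\Delta_{k+i}h_k\|\ll2^{-i/4}.
\ee

\subsection{Proof of Proposition~\ref{maximal}}
For fixed $i$, the functions $\Delta_{k+i}h_k$ with $k\geq1$ are orthogonal. So for any finite set $\mathcal I$ of positive integers,
\be\label{orth}
\Big\|\sum_{k\in\mathcal I}h_k\Big\|\leq\sum_{i\geq-1}\Big(\sum_{k\in\mathcal I}\|\Delta_{k+i}h_k\|^2\Big)^{1/2}\ll(\#\mathcal I)^{1/2}.
\ee
We finish with the Rademacher--Menshov argument. Choose $d$ with $J\leq2^d<2J$. Each interval $(0,k]$ with $k\leq J$ is a disjoint union of at most $d+1$ dyadic subintervals $\mathcal I$ of $(0,2^d]$. Therefore
\[
\max_{k\leq J}|X_k(\Psi(w))|^2\leq(d+1)\sum_{\mathcal I}\Big|\sum_{k\in\mathcal I}h_k(w)\Big|^2,
\]
where $\mathcal I$ runs over all such subintervals. By \eqref{orth}, the mean of the right-hand side is $\ll(d+1)^22^d$.\qed

\subsection{Proof of Proposition~\ref{most regular}}
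Let $V=\log|2^{1-L}P_L'|$. The polynomial $2^{1-L}P_L'$ is monic and $g\geq0$, so $\int V\,d\mu\geq0$. On the other hand, \eqref{T} gives, $\mu$-almost everywhere,
\[
e^V\leq\sum_{j=0}^{L-1}2^{-j}e^{X_{L-1}-X_j}\leq2\exp\Big(2\max_{k\leq L}|X_k|\Big).
\]
By Proposition~\ref{maximal}, therefore,
\[
\int|V|\,d\mu\leq2\int\max\{V,0\}\,d\mu\ll\sqrt L\log L\ll n^{3/10}\log n.
\]
Let $\mathcal E$ be the set of $c\in M$ at which one of the three quantities in \eqref{regular} exceeds half of the bound given there. By the inequalities of Chebyshev and Markov,
\be\label{exceptional}
\mu(\mathcal E)\ll n^{-1/9}\log^2n+n^{-1/5}\log^2n+n^{-1/10}\log n\ll n^{-1/11}.
\ee

For real $x_1,\dots,x_K,v$, write $S_k=x_1+\dots+x_k$, and let $Q$ be the largest of the four numbers
\[
0,\qquad\max_{k\leq K}|S_k|-\tfrac12n^{5/9},\qquad\max_{k\leq L}|S_k|-\tfrac12n^{2/5},\qquad|v|-\tfrac12n^{2/5}.
\]
Apply Lemma~\ref{transfer} with $F=\min\{1,Q\}$ and with the polynomials $P_1,\dots,P_K$ and $2^{1-L}P_L'$. On $M\setminus\mathcal E$ the truncation in $\Lambda$ has no effect, and $\varphi=0$. By \eqref{exceptional}, the proportion of centres with $\varphi(c)=1$ is thus $O(n^{-1/11})$.

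If instead $\varphi(c)<1$, then the truncated logarithms satisfy the bounds in \eqref{regular}. Each of them is then at most $2n^{5/9}<n$ in absolute value, so it equals the untruncated logarithm. Hence $c$ is regular.\qed

\section{Proof of Theorem~\ref{main}}\label{sec:main}

By Lemma~\ref{approx}, it remains to find the distribution of $X_K$. We first do so for the measure $\mu$, by comparing $X_K$ with a lacunary series whose coefficients depend on $c$.

\subsection{The Variance}
For an integer $Y\geq1$ and odd $m\leq Y$, put
\[
b_{m,Y}(c)=\sum_{\substack{j\geq0\\2^jm\leq Y}}a_{2^jm}(c),\qquad
\s_Y(c)=\Big(\frac12\sum_{\substack{m\leq Y\\m\text{ odd}}}|b_{m,Y}(c)|^2\Big)^{1/2}.
\]
To see that the limiting variance is positive we need the quadratic case of a rigidity theorem from~\cite{Zdunik}. Let $\omega_c$ denote the measure of maximal entropy of $f_c$.

\begin{ZD}
Let $c\in M$. If $\log|f_c'|-\log2=v-v\circ f_c$ for some $v\in L^2(\omega_c)$, then $f_c$ is critically finite with parabolic orbifold; that is, $c=0$ or $c=-2$.
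\end{ZD}

\begin{lem}\label{variance}
The series \eqref{def sigma} converges on $M$, and $\s_Y\to\s$ uniformly on $M$. The function $\s$ is continuous, and its zeros are $0$ and $-2$.
\end{lem}

\begin{proof}
Let $c\in M$. By \eqref{koebe}, Lemma~\ref{area} applies to $\psi_c$ with $p=1$. In view of \eqref{log psi},
\be\label{a tail}
\sum_{m\geq y}|a_m(c)|^2\ll y^{-1/2}\qquad(y\geq1).
\ee
The triangle inequality in $\ell^2$ now shows that \eqref{def sigma} converges, and that
\[
|\s(c)-\s_Y(c)|\ll\sum_{j\geq0}\max\{2^j,Y\}^{-1/4}\ll Y^{-1/4}\log(2Y).
\]
Each $\s_Y$ is continuous, so $\s$ is too. For $c=0$ we have $H=0$, and for $c=-2$ we have $H(x)=\log(1+x)$. In both cases every inner sum in \eqref{def sigma} is zero.

Conversely, suppose that $\s(c)=0$, and consider
\[
A(x)=\sum_{j\geq0}\ \sum_{m\text{ odd}}(a_m+a_{2m}+\dots+a_{2^jm})\,x^{2^jm}.
\]
Then $A(x)-A(x^2)=H(x)$. The expression in brackets equals $-\sum_{i>j}a_{2^im}$, whose $\ell^2$ norm in $m$ is $O(2^{-j/4})$ by \eqref{a tail}. So $\|A\|<\infty$.

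By Brolin's theorem~\cite{Brolin}, $\omega_c$ is the harmonic measure of the Julia set, which is the image of the uniform measure under the radial limits of $\psi_c$. For almost every $|u|=1$ we have
\[
\log|(f_c^k)'(\psi_c(u))|-k\log2=\sum_{j=1}^{k}\Re H(u^{-2^j})=\Re\big(A(u^{-2})-A(u^{-2^{k+1}})\big).
\]
The Birkhoff sums of $\log|f_c'|-\log2$ are therefore bounded in $L^2(\omega_c)$. Any weak limit point $v$ of their Ces\`aro means satisfies the equation in Zdunik's theorem, and so $c\in\{0,-2\}$.
\end{proof}

\subsection{A Lacunary Model for $X_K$}
In this subsection $K$ may be any positive integer. Define
\[
Z_{K,m}(w)=\frac1{\sqrt K}\sum_{k=1}^Kw^{-2^km}.
\]

\begin{lem}\label{model}
For every $Y\geq1$,
\[
\bigg\|\frac{X_K\circ\Psi}{\sqrt K}-\Re\sum_{\substack{m\leq Y\\m\text{ odd}}}(b_{m,Y}\circ\Psi)\,Z_{K,m}\bigg\|=O(Y^{-1/4})+O_Y(K^{-1/2}).
\]
\end{lem}

\begin{proof}
Let $q_k$ be the part of the series \eqref{h} with $m\leq Y$. Let $\Pi_k$ be the orthogonal projection onto the span of the $w^{-j}$ with $j\geq(Y+1)(2^k-1)$. By \eqref{term}, $h_k-q_k$ vanishes at infinity to at least this order. Hence
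\[
h_k-q_k=\Pi_kh_k-\Pi_kq_k.
\]
We have $\Delta_{k+i}\Pi_k=0$ unless $2^i>Y/4$. So \eqref{blocks} and the argument of \eqref{orth} give
\[
\Big\|\sum_{k\leq K}\Pi_kh_k\Big\|\ll\sqrt K\sum_{2^i>Y/4}2^{-i/4}\ll\sqrt K\,Y^{-1/4}.
\]

To bound $\Pi_kq_k$, write $a_m(\Psi(w))=\sum_j\beta_{m,j}w^{-j}$. The map $\Psi$ is bounded and injective on $1<|w|<2$, and $a_m$ is a polynomial. Thus $a_m\circ\Psi$ has a finite Dirichlet integral on this annulus, and $\sum_{j\geq1}j|\beta_{m,j}|^2<\infty$. Only the coefficients with $m\leq Y$ and $j\geq2^k-Y-1$ contribute to $\Pi_kq_k$. It follows that $\|\Pi_kq_k\|\ll_Y2^{-k/2}$, which is summable over $k$.

Finally, write each $m\leq Y$ as a power of $2$ times an odd number, and shift the index $k$ accordingly. On the unit circle this gives
\[
\sum_{k\leq K}q_k=\sqrt K\sum_{\substack{m\leq Y\\m\text{ odd}}}(b_{m,Y}\circ\Psi)\,Z_{K,m}+O_Y(1).
\]
Since $X_K\circ\Psi=\Re\sum_{k\leq K}h_k$, the lemma follows.
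\end{proof}

\subsection{The Distribution of $X_K$}
Let $\mathbf c$ be a random point with law $\mu$, and let $Z$ be a standard real Gaussian variable independent of $\mathbf c$.

\begin{prop}\label{clt mu}
As $K\to\infty$, the pair $\big(\mathbf c,X_K(\mathbf c)/\sqrt K\big)$ converges in distribution to $\big(\mathbf c,\s(\mathbf c)Z\big)$.
\end{prop}

\begin{proof}
We may take $\mathbf c=\Psi(w)$, with $w$ uniform on the unit circle. Kac~\cite{Kac} proved that if $\phi$ is a real trigonometric polynomial with mean zero, and if the variance of $K^{-1/2}\sum_{k\leq K}\phi(w^{2^k})$ tends to a positive limit, then this sum is asymptotically Gaussian with that variance. Fix $Y$ and take
\[
\phi(w)=\Re\sum_{\substack{m\leq Y\\m\text{ odd}}}\xi_mw^{-m}.
\]
The integers $2^km$ are distinct, so the variance is exactly $\frac12\sum|\xi_m|^2$. By the Cram\'er--Wold device, the $Z_{K,m}$ with $m\leq Y$ odd converge jointly to independent standard complex Gaussian variables $Z_m$.

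The same limit is obtained when $w$ is conditioned to lie in a fixed dyadic arc of measure $2^{-d}$. Indeed, $w^{2^d}$ is still uniform, and $Z_{K,m}(w)=Z_{K,m}(w^{2^d})+O(d/\sqrt K)$. Since $\Psi(w)$ is a limit in probability of dyadic step functions, $\big(\mathbf c,(Z_{K,m})_m\big)$ converges in distribution to $\big(\mathbf c,(Z_m)_m\big)$, with the $Z_m$ independent of $\mathbf c$. Consequently
\[
\Big(\mathbf c,\ \Re\sum_{\substack{m\leq Y\\m\text{ odd}}}b_{m,Y}(\mathbf c)Z_{K,m}\Big)\longrightarrow\big(\mathbf c,\s_Y(\mathbf c)Z\big)
\]
in distribution. We test this against a bounded Lipschitz function and let $Y\to\infty$. Lemmas~\ref{variance} and~\ref{model} then give the proposition.
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{main}}
Let $K$ again be given by \eqref{KL}, and let $\mathbf c_n$ be uniformly distributed on $\Cn$. Put
\[
\widetilde X=\sum_{k=1}^K\Lambda\circ P_k.
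\]
If $F:\C\times\mathbb R\to\mathbb R$ is bounded and Lipschitz, Lemma~\ref{transfer} shows that
\[
\mathbb E\,F\big(\mathbf c_n,\widetilde X(\mathbf c_n)/\sqrt n\big)=\mathbb E\,F\big(\mathbf c,\widetilde X(\mathbf c)/\sqrt n\big)+O_F(1/n).
\]
We have $\widetilde X=X_K$ at regular centres and on $M\setminus\mathcal E$. By Proposition~\ref{most regular} and \eqref{exceptional}, we may replace $\widetilde X$ by $X_K$ on both sides at the cost of $o(1)$. Since $K\sim n$, Proposition~\ref{clt mu} yields
\be\label{clt centres}
\big(\mathbf c_n,X_K(\mathbf c_n)/\sqrt n\big)\longrightarrow\big(\mathbf c,\s(\mathbf c)Z\big)
\ee
in distribution.

At a regular centre, Lemmas~\ref{approx} and~\ref{approx W} give
\[
\log\diam W_c+n\log4=-2X_K(c)+O(n^{2/5}\log n).
\]
The error term is $o(\sqrt n)$, and $Z$ is symmetric. Hence
\be\label{clt diam}
\Big(\mathbf c_n,\frac{\log\diam W_{\mathbf c_n}+n\log4}{\sqrt n}\Big)\longrightarrow\big(\mathbf c,2\s(\mathbf c)Z\big).
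\ee
By Lemma~\ref{variance}, the map $(c,x)\mapsto\big(c,x/(2\s(c))\big)$ is continuous on $M\times\mathbb R$ except where $c\in\{0,-2\}$. This event has probability zero, because $\mu$ has no atoms. By the continuous mapping theorem, the image of the left-hand side of \eqref{clt diam} converges in distribution to $(\mathbf c,Z)$. The boundary of $B\times[a,b]$ is a null set for this limit, and Theorem~\ref{main} follows.\qed

\begin{proof}[Proof of Corollary~\ref{mixture}]
By \eqref{clt diam} the limit is $2\s(\mathbf c)Z$, which has the stated characteristic function. The continuous function $\s$ is positive $\mu$-almost everywhere and vanishes at the point $-2$ of the support of $\mu$. So it is not almost everywhere constant. The ratio of the fourth moment of the limit to the square of its variance is then
\[
3\int\s^4\,d\mu\Big/\Big(\int\s^2\,d\mu\Big)^2>3.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{shape} and~\ref{derivative}}\label{sec:other}

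Theorem~\ref{shape} is the combination of Lemma~\ref{approx W} and Proposition~\ref{most regular}. For the discriminant in Theorem~\ref{derivative} we also need a crude bound at the centres which are not regular.

\begin{prop}\label{crude}
Every root $c$ of $P_n$ satisfies $4^{-n}\leq|P_n'(c)|\leq4^n$. This holds for all $n\geq1$.
\end{prop}

\begin{proof}
The upper bound was noted in Section~\ref{sec:approx}. Suppose first that $c\in\Cn$. For $x$ near $c$, let $z(x)$ be the attracting periodic point of $f_x$ near $0$. From $z=f_x^n(z)=P_n(x)+O_c(|z|^2)$ we get $z'(c)=P_n'(c)$. Since
\[
\lambda_{W_c}(x)=\prod_{k=0}^{n-1}2f_x^k(z(x)),
\]
it follows that $\lambda_{W_c}'(c)=2D_{n-1}(c)P_n'(c)$. The inverse of $\lambda_{W_c}$ is bounded by $2$ on the unit disc, so $|\lambda_{W_c}'(c)|\geq\frac12$. Together with $|D_{n-1}(c)|\leq4^{n-1}$, this gives the lower bound.

Any other root lies in $\mathcal C_d$ for a proper divisor $d$ of $n$. The recursion $P_{k+1}'=2P_kP_k'+1$ then shows that $P_k'(c)$ has period $d$ in $k\geq1$. So $P_n'(c)=P_d'(c)$, and the previous case applies.
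\end{proof}

\begin{proof}[Proof of Theorem~\ref{derivative}]
By \eqref{approx P}, \eqref{clt centres} and Proposition~\ref{most regular},
\[
\Big(\mathbf c_n,\frac{\log|P_n'(\mathbf c_n)|-n\log2}{\sqrt n}\Big)\longrightarrow\big(\mathbf c,\s(\mathbf c)Z\big)
\]
in distribution. Dividing by $\s(\mathbf c_n)$ as in the proof of Theorem~\ref{main}, we obtain the first assertion.

For the second, we have
\[
\log|\operatorname{disc}P_n|=\sum_{P_n(c)=0}\log|P_n'(c)|.
\]
A regular centre contributes $n\log2+O(n^{5/9})$, by \eqref{regular} and \eqref{approx P}. There are $O(2^nn^{-1/11})$ other roots, and each contributes $O(n)$ by Proposition~\ref{crude}. Adding these contributions gives the formula.
\end{proof}

\section*{Final Comments}

It is conjectured that the polynomial whose roots are the points of $\Cn$ is irreducible over $\mathbb Q$. We have not needed this, since Galois stability is the only arithmetic property used above. The limit laws remain true if $\Cn$ is replaced by any Galois-stable subset with at least $2^n/n$ elements. The only change is that the error in Lemma~\ref{transfer} becomes $O(n^{-1/2})$.

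We have not obtained a rate of convergence in Theorem~\ref{main}. By our method this would require, among other things, a lower bound for $\s(c)$ near $c=-2$. Nor have we determined the orientation $\arg s(c)$ of a typical cardioid. We expect it to be uniformly distributed, but it depends on the last $O(\log n)$ points of the critical orbit, which Lemma~\ref{transfer} does not reach.

\end{document}
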